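\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\s{\sigma}
\def\d{\delta}
\def\Z{{\mathbb Z}}
\def\cpo{{\mathbb C}P^1}
\def\G{\widehat{\Gamma}}

\begin{document}

\title{On signatures of Lefschetz fibrations of small genus}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that for every $g\geq 3$, every integer is the signature of a
genus-$g$ Lefschetz fibration over $S^2$ with simply connected and minimal
total space. Since the signature is negative in genus one and two, this
determines the fiber genera in which nonnegative signatures occur. The
proof plays high powers of two relations on the four-holed torus against
each other. For $g\geq 4$ all singular fibers can be taken irreducible,
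and we obtain a single contact three-manifold whose Stein fillings have
every integer as signature.
\end{abstract}

\maketitle

\section{Introduction}

A genus-one Lefschetz fibration over $S^2$ with $n$ singular fibers has
signature $-2n/3$. A genus-two fibration with $n$ irreducible and $s$
reducible singular fibers has signature $-(3n+s)/5$ (see \cite{ma}). For a
long time the signature was negative in all known examples of higher genus
as well (cf. \cite{oz}), until Baykur and Hamada \cite{bh} realized every
integer as the signature of a Lefschetz fibration over $S^2$. Their
construction is built around a fibration of genus nine, and it leaves open
the question of which fiber genera allow this. To our knowledge, no example
of nonnegative signature was known in genus three or four. Fibrations of
genus four with positive signature do exist over a base of genus two; see
\cite{bss}. Our purpose is to answer the question over the sphere. In the
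statements below, Lefschetz fibrations are relatively minimal and have at
least one singular fiber.

\begin{theorem}\label{main}
Let $g\geq 3$ and $\s\in\Z$. There are infinitely many pairwise
non-homeomorphic, simply connected, minimal symplectic four-manifolds of
signature $\s$ which admit a genus-$g$ Lefschetz fibration over $S^2$. If
$g\geq 4$, the fibrations can be chosen with irreducible singular fibers
only.
\end{theorem}

Thus nonnegative signatures occur in genus $g$ if and only if $g\geq 3$.
The examples fill a whole sector of the geography plane. Recall that
$\chi_h=(e+\s)/4$ and $c_1^2=8\chi_h+\s$, where $e$ is the Euler
characteristic.

\begin{theorem}\label{geography}
Put $\lambda_3=41/5$, and $\lambda_g=35/4$ for $g\geq 4$. For each
$g\geq 3$ there is a constant $C$ such that every pair of integers $(x,y)$
with
$$5x+C\leq y\leq \lambda_g\, x-C$$
is the pair $(\chi_h,c_1^2)$ of a simply connected, minimal symplectic
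four-manifold which admits a genus-$g$ Lefschetz fibration over $S^2$.
\end{theorem}

Baykur and Van Horn-Morris \cite{bv} found contact three-manifolds having
Stein fillings of arbitrarily negative signature. Our factorizations show
that there is no upper bound either.

\begin{theorem}\label{stein}
For each $g\geq 4$ there is a positive integer $k$ with the following
property. Consider the open book whose page has genus $g$ and one boundary
component, and whose monodromy is the $k$-th power of the boundary twist.
For every $\s\in\Z$, the contact three-manifold supported by this open book
has infinitely many pairwise non-homeomorphic, simply connected Stein
fillings of signature $\s$.
\end{theorem}

We write $\Sigma_{g,r}$ for the compact oriented surface of genus $g$ with
$r$ holes, and $\Gamma(S)$ for the mapping class group of a surface $S$,
with the boundary fixed pointwise. Suppose that a genus-$g$ Lefschetz
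fibration over a closed surface of genus $h$ has disjoint sections of
self-intersection $-k_1,\ldots,-k_r$. Removing neighborhoods of the
sections turns its monodromy into a relation
\begin{equation}\label{dictionary}
\prod_{j=1}^h[A_j,B_j]\ \prod_i t_i=
t_{\d_1}^{k_1}\cdots t_{\d_r}^{k_r}
\end{equation}
in $\Gamma(\Sigma_{g,r})$. Here the $t_i$ are the right-handed twists along
the vanishing cycles and the curves $\d_i$ are parallel to the holes.
Conversely, such a relation defines a fibration with such sections
(cf. \cite{ekkos,bkm}).

Korkmaz and Ozbagci \cite{ko} wrote the boundary multitwist of a torus with
up to nine holes as a product of twelve twists, and took powers of these
relations to locate sections of the elliptic surfaces $E(n)$. We also take
powers of holed-torus relations, but we place the torus in a surface of
genus $g$ so that its holes become nonseparating curves. A high power of a
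boundary twist can then be cancelled against the same power of an interior
twist, at a cost that does not depend on the exponent. For genus three we
use two relations on the four-holed torus. The first is a twelve-twist
relation of the kind found in \cite{ko}, arranged so that ten of its twists
form two multitwists. It has a surplus of six interior twists available for
cancellation, and its signature is $-4$. The second has a surplus of ten
boundary twists, and its signature is $7$. Five copies of the first balance
three copies of the second, and the total signature is $1$.

Several ingredients come from earlier work. The signature of a relation is
due to Endo and Nagami \cite{en}. Cancelling boundary twists of embedded
relations against interior twists is the method of \cite{bh}, where it is
done exactly, one twist at a time. Long positive factorizations were
produced from commutators by Baykur and Van Horn-Morris \cite{bv}. The
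observation that a commutator with one fixed entry has a fixed cost is due
to Dalyan, Korkmaz and Pamuk \cite{dkp}; see also \cite{bmv}. Our
five-holed torus relation is modelled on one of Beauville's elliptic
surfaces \cite{be}, and our six-holed torus relation comes from an
arrangement of elliptic curves of the kind used by Hirzebruch \cite{hi}.

For general facts on Lefschetz fibrations and mapping class groups we refer
to \cite{gs} and \cite{fm}. From now on a curve and the right-handed twist
along it have the same name, and products are read from right to left. A
\emph{positive word} is a product of right-handed twists, and $|W|$ is its
length. A \emph{multitwist} is a positive word in pairwise disjoint curves.

\section{Signature of a relation}\label{signature}

Let $S$ be a compact connected oriented surface. Let $F(S)$ be the free
group on the isotopy classes of simple closed curves in $S$, including
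null-homotopic and boundary parallel ones. A word is a \emph{relator} if it
is trivial in $\Gamma(S)$. A relator $w$ defines an achiral Lefschetz
fibration $Z(w)\to S^2$ with fiber $S$, which is a product near
$\partial S$. Let $\s(w)$ be the signature of $Z(w)$. The next lemma is
well known (cf. \cite{en,bh}), and we recall its proof in the Appendix.

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] The function $\s$ is a homomorphism from the group of relators
to $\Z$. It is invariant under conjugation in $F(S)$.
\item[(b)] For every word $f$ and every curve $c$ we have
$\s(f\,c\,f^{-1}\,f(c)^{-1})=0$.
\item[(c)] If $S$ is embedded in the interior of $S'$, preserving
orientation, then a relator on $S$ has the same signature on $S'$.
\item[(d)] If $c$ is null-homotopic, then $\s(c)=-1$.
\item[(e)] On the closed torus, a relator which is a positive word in
twelve nonseparating curves has signature $-8$.
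\end{enumerate}
\end{lemma}

Let $z$ generate an infinite cyclic group. Define $\G(S)$ to be the
quotient of $F(S)\times\langle z\rangle$ by the elements $wz^{-\s(w)}$,
where $w$ is a relator. By (a) these elements form a normal subgroup, and
$\G(S)$ is a central extension of $\Gamma(S)$ by $\langle z\rangle\cong\Z$.
An equation $w=w'z^s$ in $\G(S)$ says that $w=w'$ in $\Gamma(S)$ and that
this relation has signature $s$.

By (b) we have $fcf^{-1}=f(c)$ in $\G(S)$. Hence disjoint curves commute,
boundary parallel curves are central, and a conjugate of a positive word is
a positive word of the same length. By (c), an embedding $S\subset S'$
induces a homomorphism $\G(S)\to\G(S')$ which fixes $z$. By (d), a
null-homotopic curve is equal to $z^{-1}$. So we can find the signature of
a relation by filling the holes with disks.

\section{Relations on spheres and tori with holes}\label{relations}

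We will need six relations. Each of them has one of the two forms
$$U\,W\,V=\Delta\,z^s\qquad\mbox{or}\qquad [A,B]\,W=\Delta\,z^s,$$
where $U$ and $V$ are multitwists, $W$ is a positive word, $\Delta$ is a
positive word in the boundary parallel curves $\d_i$, and
$[A,B]=ABA^{-1}B^{-1}$.

\subsection{Four-holed sphere}

In the lantern relation a product of three twists equals
$\d_1\d_2\d_3\d_4$. Call the three curves $U$, $W$ and $V$. After the holes
are filled, the two sides become $z^{-3}$ and $z^{-4}$. Therefore
\begin{equation}\label{S4}
UWV=\d_1\d_2\d_3\d_4\,z,\qquad |U|=|W|=|V|=1.
\end{equation}

\subsection{Six-holed sphere}\label{sixsphere}

Project $\cpo\times\cpo$ to the first factor, with coordinate $t$. Let
$S_1,\ldots,S_6$ be the graphs of the functions
$$0,\quad \infty,\quad 1,\quad t^2,\quad t,\quad -t .$$
Their self-intersections are $0,0,0,4,2,2$. They meet in four fibers only.
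\begin{itemize}
\item Over $t=0$ the sections $S_1,S_4,S_5,S_6$ pass through one point.
After this point is blown up only $S_1$ and $S_4$ still meet, and a second
blow-up separates them.
\item Over $t=\infty$ the same holds with $S_2$ in place of $S_1$.
\item Over $t=1$ the sections $S_3,S_4,S_5$ pass through one point with
distinct tangents. We blow it up.
\item Over $t=-1$ the same holds for $S_3,S_4,S_6$.
\end{itemize}
After these six blow-ups the sections are disjoint, with
self-intersections $-2,-2,-2,-2,-1,-1$. The four singular fibers are
reduced and nodal. So (\ref{dictionary}) gives a relation on the six-holed
sphere, which we write as
\begin{equation}\label{S6}
UWV=\d_1^2\d_2^2\d_3^2\d_4^2\d_5\d_6\,z^4,\qquad |U|=|W|=|V|=2.
\end{equation}
The two curves of $U$ are disjoint and enclose the sets of holes $\{1,4\}$
and $\{1,4,5,6\}$. Those of $V$ are disjoint and enclose $\{2,4\}$ and
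$\{2,4,5,6\}$. Those of $W$ enclose $\{3,4,5\}$ and $\{3,4,6\}$. The
exponent of $z$ is $10-6=4$, as one sees by filling the holes.

\subsection{Five-holed torus}

We start on the one-holed torus, with boundary curve $\d$. For a suitable
basis of its first homology, the twist along the curve of class $(p,q)$
acts by the matrix
$$\begin{pmatrix}1-pq&p^2\\-q^2&1+pq\end{pmatrix}.$$
Let $\a_1,\b_1,\a_2,\b_2$ be curves of classes $(1,0),(0,1),(2,5),(1,2)$.
Then $\a_1\b_1^5\a_2\b_2^5$ acts by
$$\begin{pmatrix}1&1\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\-5&1\end{pmatrix}
\begin{pmatrix}-9&4\\-25&11\end{pmatrix}
\begin{pmatrix}-9&5\\-20&11\end{pmatrix}
=\begin{pmatrix}1&0\\0&1\end{pmatrix}.$$
The kernel of $\Gamma(\Sigma_{1,1})\to SL(2,\Z)$ is generated by $\d$. The
abelianization $\Gamma(\Sigma_{1,1})\to\Z$ sends every nonseparating twist
to $1$ and $\d$ to $12$. Hence
$$\a_1\b_1^5\a_2\b_2^5=\d\quad\mbox{in }\Gamma(\Sigma_{1,1}).$$

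Consider the five-fold cyclic cover of $\Sigma_{1,1}$ given by
$(p,q)\mapsto q \pmod 5$. It is a torus with five holes. The preimage of
$\a_i$ consists of five disjoint curves, and the twist $\a_i$ lifts to the
multitwist along them. Call these multitwists $U$ and $V$ for $i=1$ and
$i=2$. The preimage of $\b_i$ is a single curve $\tilde\b_i$, and $\b_i^5$
lifts to the twist $\tilde\b_i$. Finally, $\d$ lifts to $\d_1\cdots\d_5$.
All these lifts fix the boundary pointwise, and isotopies relative to the
boundary lift as well. So
$$U\,\tilde\b_1\,V\,\tilde\b_2=\d_1\d_2\d_3\d_4\d_5
\quad\mbox{in }\Gamma(\Sigma_{1,5}).$$
The twelve curves on the left are nonseparating. When the holes are filled,
the left side becomes $z^{-8}$ by Lemma~\ref{basic}(e), and the right side
becomes $z^{-5}$. Let $W$ be the product of the twists along $\tilde\b_1$
and $V(\tilde\b_2)$. We get
\begin{equation}\label{T5}
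UWV=\d_1\d_2\d_3\d_4\d_5\,z^{-3},\qquad |U|=|V|=5,\quad |W|=2.
\end{equation}

\subsection{Six-holed torus}

Let $\omega=e^{2\pi i/3}$ and $E={\mathbb C}/\Z[\omega]$. Multiplication by
$\omega$ has three fixed points $p_1,p_2,p_3$ on $E$. Project $E\times E$
to the first factor, and take the six sections
$$x\mapsto x,\quad x\mapsto\omega x,\quad x\mapsto\omega^2x,\quad
x\mapsto p_1,\quad x\mapsto p_2,\quad x\mapsto p_3 .$$
Each is a translate of a subgroup, so each has self-intersection zero.

If $\omega^ix=\omega^jx$ with $i\not\equiv j \pmod 3$, then $x$ is a fixed
point. If $\omega^ix=p_j$, then $x=p_j$. So the sections meet only at the
three points $(p_j,p_j)$. Through each of these pass the first three
sections and one constant section, with distinct tangents. Blow up the
three points. The sections become disjoint, with self-intersections
$-3,-3,-3,-1,-1,-1$, and the fibration acquires three nodes. By
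(\ref{dictionary}) we have, in $\Gamma(\Sigma_{1,6})$,
$$[A,B]\,\g_1\g_2\g_3=\d_1^3\d_2^3\d_3^3\d_4\d_5\d_6 ,$$
where $\g_j$ bounds a disk containing the holes $1,2,3$ and $3+j$.

Lift $A$ and $B$ to $\G(\Sigma_{1,6})$ and fill the holes. The mapping
classes $A$ and $B$ become trivial, because the fibration is a blow-up of a
product. So their lifts become powers of $z$, and the commutator
disappears. The left side becomes $z^{-3}$ and the right side $z^{-12}$.
With $W=\g_1\g_2\g_3$, this gives
\begin{equation}\label{T6}
[A,B]\,W=\d_1^3\d_2^3\d_3^3\d_4\d_5\d_6\,z^{9},\qquad |W|=3.
\end{equation}

\subsection{Four-holed torus}

Fill the fifth hole in (\ref{T5}), and the fifth and sixth holes in
(\ref{T6}). Each filled hole contributes a factor $z^{-1}$. We obtain two
relations on the four-holed torus:
\begin{eqnarray}
UWV&=&\d_1\d_2\d_3\d_4\,z^{-4},\qquad |U|=|V|=5,\quad |W|=2,\label{T4}\\
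{}[A,B]\,W&=&\d_1^3\d_2^3\d_3^3\d_4\,z^{7},\qquad |W|=3.\label{T4c}
\end{eqnarray}
The twelve curves on the left of (\ref{T4}) are still nonseparating. Each
curve of $W$ in (\ref{T4c}) bounds a disk containing at least three holes.

\section{Powers of the relations}\label{powers}

Fix $g\geq 3$. Let $\Sigma=\Sigma_{g,1}$, with boundary curve $\d$, and let
$\Sigma_g$ be the closed surface obtained by filling the hole. We embed the
surfaces of Section~\ref{relations} in $\Sigma$ as follows.
\begin{itemize}
\item To the four holes of the four-holed sphere, attach a copy of
$\Sigma_{g-3,5}$.
\item For the five-holed torus, assume $g\geq 4$. Join two holes by an
annulus, and attach a copy of $\Sigma_{g-4,4}$ to the other three.
\item In the remaining cases, group the holes in the pairs $\{1,2\}$,
$\{3,4\}$ and, if there are six holes, $\{5,6\}$. Join all pairs but the
last by annuli. Join the last pair by a connected surface with three holes
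and of the appropriate genus. This requires $g\geq 3$ for the four-holed
torus and the six-holed sphere, and $g\geq 4$ for the six-holed torus.
\end{itemize}

All curves of $U$, $V$ and $\Delta$ are then nonseparating in $\Sigma$. So
are the curves of $W$, except possibly in (\ref{T6}) and (\ref{T4c}). For
the six-holed sphere this holds because none of the sets of holes listed in
Section~\ref{sixsphere} is a union of pairs. In (\ref{T6}) and (\ref{T4c}),
a curve of $W$ has a one-holed torus on one side and a nonseparating curve
$\d_i$ on the other. So it does not bound a disk in $\Sigma_g$.

To each relation we assign three numbers: the length $n=|W|$, the surplus
$d=|\Delta|-|U|-|V|$, and the signature $s$. For the commutator relations
we set $|U|=|V|=0$.

\begin{center}
\begin{tabular}{c|l|r|r|r|c}
relation & surface & $n$ & $d$ & $s$ & genus\\ \hline
(\ref{S4}) & four-holed sphere & $1$ & $2$ & $1$ & $g\geq 3$\\
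(\ref{S6}) & six-holed sphere & $2$ & $6$ & $4$ & $g\geq 3$\\
(\ref{T5}) & five-holed torus & $2$ & $-5$ & $-3$ & $g\geq 4$\\
(\ref{T6}) & six-holed torus & $3$ & $12$ & $9$ & $g\geq 4$\\
(\ref{T4}) & four-holed torus & $2$ & $-6$ & $-4$ & $g\geq 3$\\
(\ref{T4c}) & four-holed torus & $3$ & $10$ & $7$ & $g\geq 3$
\end{tabular}
\end{center}

\medskip

Fix a nonseparating curve $c$ in $\Sigma$.

\begin{lemma}\label{power}
Take one of the relations in the table. There are elements
$h_1,\ldots,h_r$ of $\G(\Sigma)$ with the following property. For every
$m\geq 0$ there is a product $W_m$ of $m$ conjugates of $W$ such that
$$W_m=z^{sm}\,h_1'\cdots h_r'\,c^{\,dm},$$
where $h_i'$ is a conjugate of $h_i$.
\end{lemma}

\begin{proof}
We first compute on the subsurface, where $\Delta$ is central. Suppose that
$UWV=\Delta z^s$. Put
$$W_m=(U^{1-m}WU^{m-1})\cdots(U^{-1}WU)\,W=U^{-m}(UW)^m .$$
Since $UW=z^s\Delta V^{-1}$, we have
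\begin{equation}\label{first}
W_m=z^{sm}\,U^{-m}\Delta^mV^{-m}.
\end{equation}
Suppose instead that $[A,B]W=\Delta z^s$, so that
$W=z^s(BAB^{-1})A^{-1}\Delta$. Put
$$W_m=(B^{m-1}WB^{1-m})\cdots(BWB^{-1})\,W .$$
The product telescopes, and
\begin{equation}\label{second}
W_m=z^{sm}\,(B^mAB^{-m})\,A^{-1}\Delta^m .
\end{equation}

Now pass to $\G(\Sigma)$. The curves of a multitwist commute. So
$U^{-m}$, $V^{-m}$ and $\Delta^m$ are products of powers $a^{\pm m}$ of
fixed nonseparating curves $a$, and the exponents add up to $dm$. For each
such curve choose $f\in\G(\Sigma)$ with $f(c)=a$. For every $j\in\Z$,
$$a^j=f\,c^jf^{-1}=f\cdot(c^jf^{-1}c^{-j})\cdot c^j .$$
Substitute this into (\ref{first}) or (\ref{second}), and move all powers
of $c$ to the right. This only conjugates the other factors. These factors
are conjugates of the elements $f^{\pm1}$ and, in (\ref{second}), of
$A^{\pm 1}$. They form a list which does not depend on $m$.
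\end{proof}

\begin{proposition}\label{factor}
Fix $g\geq 3$ and a collection of relations from the table which are
available in genus $g$, with numbers $(n_i,d_i,s_i)$. There are integers
$k>0$, $\ell_0$ and $\s_0$ with the following property. Whenever the
integers $m_i\geq 0$ satisfy
$$\sum_i d_im_i\leq 0,$$
there is a positive word $R$ with $R=\d^k$ in $\Gamma(\Sigma)$ and
$$|R|=\ell_0+\sum_i(n_i-d_i)m_i .$$
It defines a relatively minimal genus-$g$ Lefschetz fibration $X\to S^2$,
where $X$ is a simply connected, minimal symplectic manifold with
$$\s(X)=\s_0+\sum_i s_im_i .$$
If neither {\rm(\ref{T6})} nor {\rm(\ref{T4c})} is in the collection, then
all curves of $R$ are nonseparating.
\end{proposition}

\begin{proof}
Put $d=\sum d_im_i$ and $s=\sum s_im_i$. Let $P$ be the product of the
words $W_{m_i}$ given by Lemma~\ref{power}. It is a positive word of length
$\sum n_im_i$. Moving the powers of $c$ to the right once more, we get
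$$P=z^s\,h_1'\cdots h_r'\,c^{\,d}.$$
Here $h_j'$ is conjugate to $h_j$, and the list $h_1,\ldots,h_r$ does not
depend on the $m_i$. Hence
\begin{equation}\label{closing}
P\,c^{-d}\,(h_r')^{-1}\cdots(h_1')^{-1}=z^s .
\end{equation}
Since $d\leq 0$, the word $c^{-d}$ is positive.

Let $c_1,\ldots,c_{2g}$ be a chain of curves in $\Sigma$, and put
$Q=(c_1\cdots c_{2g})^{4g+2}$. The chain relation says that $Q=\d$ in
$\Gamma(\Sigma)$. So $c_1^{-1}\d$ is a positive word in nonseparating
curves, and by conjugation the same holds with any nonseparating curve in
place of $c_1$. Nonseparating twists generate $\Gamma(\Sigma)$. Therefore
we can write, once and for all,
$$h_j^{-1}=P_j\,\d^{-k_j}z^{-u_j}\quad\mbox{in }\G(\Sigma),$$
where $P_j$ is a positive word in nonseparating curves, $k_j\geq 0$ and
$u_j\in\Z$. Both $\d$ and $z$ are central. So
$(h_j')^{-1}=P_j'\,\d^{-k_j}z^{-u_j}$ with the same exponents, where $P_j'$
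is a conjugate of $P_j$. Write $Q=\d z^{u}$ in $\G(\Sigma)$, and define
$$R=P\,c^{-d}\,P_r'\cdots P_1'\,Q\,Q .$$
By (\ref{closing}),
$$R=\d^k\,z^{\,s+2u+\sum u_j},\qquad\mbox{where } k=2+\sum k_j .$$
The length of $R$ is as stated, with $\ell_0=2|Q|+\sum|P_j|$.

Fill the hole of $\Sigma$, so that $\d$ becomes $z^{-1}$. Then $R$ becomes
a positive relator on $\Sigma_g$ of signature $\s_0+s$, where
$\s_0=2u+\sum u_j-k$. This is the signature of the corresponding fibration
$X\to S^2$. Every curve of $R$ is nonseparating or is the image of a curve
of one of the words $W$. So none of them bounds a disk in $\Sigma_g$, and
the last assertion of the proposition also follows.

The manifold $X$ is symplectic by \cite[Theorem 10.2.18]{gs}. The fibration
has a section of self-intersection $-k$, and its vanishing cycles include
$c_1,\ldots,c_{2g}$, which normally generate $\pi_1(\Sigma)$. So $X$ is
simply connected. Splitting off the last factor $Q$ exhibits $X$ as a fiber
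sum of two relatively minimal Lefschetz fibrations, both with singular
fibers. Such a sum is minimal by a theorem of Usher \cite{us}.
\end{proof}

\section{Signatures of the Lefschetz fibrations}

The manifold $X$ in Proposition~\ref{factor} has Euler characteristic
$4-4g+|R|$. The number $n-d+s$ equals $4$ for the relations (\ref{T5}) and
(\ref{T4}), and it vanishes for the other four. Each collection below
contains exactly one of (\ref{T5}) and (\ref{T4}). If $m$ is its
multiplicity, then
\begin{equation}\label{chi}
\chi_h(X)=\chi_0+m
\end{equation}
for a constant $\chi_0$. The constants $k$, $\s_0$ and $\chi_0$ depend only
on $g$ and on the collection.

We begin with the case that includes genus three. Let $g\geq 3$, and use
(\ref{T4}), (\ref{T4c}) and (\ref{S4}) with multiplicities $m$, $a$ and
$b$. The hypothesis of Proposition~\ref{factor} is $10a+2b\leq 6m$, and
$$\s(X)-\s_0=7a+b-4m .$$
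Given an integer $j$ with $0\leq j\leq 21m/5-3$, write $j=7a+b$ with
$a\geq 0$ and $0\leq b\leq 6$. Then
$$10a+2b=\frac{10j+4b}{7}\leq\frac{42m-30+24}{7}\leq 6m .$$
So for each $m\geq 0$, the number $\s(X)-\s_0$ takes every integer value in
the interval
\begin{equation}\label{I1}
[\,-4m,\ m/5-3\,].
\end{equation}

Next let $g\geq 4$, and use (\ref{T5}), (\ref{T6}) and (\ref{S4}) with
multiplicities $m$, $a$ and $b$. The hypothesis is $12a+2b\leq 5m$, and
$\s(X)-\s_0=9a+b-3m$. If $0\leq j\leq 15m/4-4$ and $j=9a+b$ with
$0\leq b\leq 8$, then $12a+2b=(4j+2b)/3\leq 5m$. So $\s(X)-\s_0$ takes
every integer value in
\begin{equation}\label{I2}
[\,-3m,\ 3m/4-4\,].
\end{equation}

Finally let $g\geq 4$, and use (\ref{T5}), (\ref{S6}) and (\ref{S4}) with
multiplicities $m$, $a$ and $b$. Now all vanishing cycles are
nonseparating. The hypothesis is $6a+2b\leq 5m$, and
$\s(X)-\s_0=4a+b-3m$. If $0\leq j\leq 10m/3-1$ and $j=4a+b$ with
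$0\leq b\leq 3$, then $6a+2b=(3j+b)/2\leq 5m$. So $\s(X)-\s_0$ takes every
integer value in
\begin{equation}\label{I3}
[\,-3m,\ m/3-1\,].
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}]
Use the first collection if $g=3$ and the third if $g\geq 4$. For all large
$m$, the integer $\s-\s_0$ lies in the interval (\ref{I1}) or (\ref{I3}),
respectively. By (\ref{chi}), different values of $m$ give manifolds of
signature $\s$ with different Euler characteristics.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{geography}]
Use the first collection if $g=3$ and the second if $g\geq 4$. Given
$(x,y)$, put $m=x-\chi_0$ and $\s=y-8x$. The hypothesis reads
$$-3x+C\leq\s\leq(\lambda_g-8)\,x-C ,$$
where $\lambda_g-8$ is $1/5$ or $3/4$. If $C$ is large enough in terms of
$\chi_0$ and $\s_0$, this forces $m\geq 0$ and places $\s-\s_0$ in
(\ref{I1}) or (\ref{I2}), respectively. The resulting manifold has
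$\chi_h=x$ and $c_1^2=8x+\s=y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stein}]
Use the third collection, and let $k$ be its constant. Each factorization
$R=\d^k$ defines a Lefschetz fibration $Y\to D^2$ with fiber $\Sigma$ and
nonseparating vanishing cycles. So $Y$ carries a Stein structure
\cite{lp,ao}, which fills the contact structure supported by the open book
$(\Sigma,\d^k)$ (see \cite{pl}). It is simply connected because $R$
contains $c_1,\ldots,c_{2g}$.

The manifold $Y$ is the complement in $X$ of a neighborhood of the union of
a regular fiber and the section. The intersection form of this neighborhood
has determinant $-1$ and rank two, hence signature zero. So $\s(Y)=\s(X)$
by Novikov additivity. By (\ref{I3}), a given signature occurs for all
large $m$. By (\ref{chi}), the Euler characteristic $1-2g+|R|$ of $Y$ then
increases with $m$.
\end{proof}

\noindent{\bf Remark.} Our genus-three fibrations of nonnegative signature
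may have reducible fibers, since the curve $\g_1$ in (\ref{T4c}) encloses
all four holes and so separates $\Sigma$. If we use (\ref{S6}) instead,
with the same multiplicity as (\ref{T4}), then both the surpluses and the
signatures cancel exactly. This gives genus-three fibrations with
irreducible fibers, constant signature and arbitrarily large $\chi_h$, so
that $c_1^2/\chi_h$ tends to $8$. We do not know whether a genus-three
fibration with only irreducible fibers can have nonnegative signature.

\section{Appendix}

Here we prove Lemma~\ref{basic}. At first, words are not assumed to be
reduced.

Suppose that $S$ is closed. A word $w$ defines an achiral Lefschetz
fibration $Y(w)\to D^2$. If $w$ is a relator, then
$Z(w)=Y(w)\cup(D^2\times S)$. By Novikov additivity, $\s(w)$ is the
signature of $Y(w)$, whatever the gluing.

If $S$ has boundary, we close up $Y(w)$ using an isotopy relative to
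$\partial S$, so that $\partial Z(w)=S^2\times\partial S$. For
$S\subset S'$, the fibration with fiber $S'$ is obtained by attaching
$S^2\times(S'\setminus{\rm int}\,S)$, which has signature zero. Novikov
additivity gives (c). In particular, we may fill the holes and prove the
other statements for closed $S$.

Let $w=w_1\,\rho\,w_2$, where $w$ and $\rho$ are relators. The critical
values belonging to $\rho$ lie in a disk over whose boundary the fibration
is trivial. So $Z(w)$ is a fiber sum of $Z(\rho)$ and $Z(w_1w_2)$, and
$$\s(w)=\s(\rho)+\s(w_1w_2).$$
For $\rho=cc^{-1}$ or $\rho=c^{-1}c$, we can take $Z(\rho)$ to be the
double of $Y(c^{\pm1})$. Hence $\s(\rho)=0$. It follows that $\s$ is
unchanged by free reduction and is additive, and that
$\s(fwf^{-1})=\s(w)+\s(ff^{-1})=\s(w)$. This is (a).

Hurwitz moves do not change $Y(w)$, and they transform the word $f\,c$ into
$f(c)\,f$. So they transform the relator in (b) into a freely trivial word,
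which proves (b). If $c$ is null-homotopic, then $Y(c)$ is $D^2\times S$
blown up once, which proves (d). Part (e) is the case $n=12$ of the formula
$\s=-2n/3$ for elliptic Lefschetz fibrations; see \cite[Chapter 8]{gs}.

\end{document}
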